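\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gp}[1]{\mathbf{#1}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Nr}{{\rm Nr}}
\newcommand{\Ht}{{\rm Ht}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\covol}{{\rm covol}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\vo}{\mathfrak{o}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\vq}{\mathfrak{q}}
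\newcommand{\vb}{\mathfrak{b}}
\newcommand{\vd}{\mathfrak{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Subconvexity with Arbitrary Ramification]{Subconvexity for $\GL_n$ with Arbitrary Ramification\\ over Fields of Large Discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove subconvex bounds for standard $L$-functions on $\GL_n$, for every $n$, and for their Rankin--Selberg convolutions with unramified forms. Nothing is assumed about the factorization of the level or the type of the local components at the finite places. The base field varies: its discriminant $D$ and the conductor $D^{\alpha}$ tend to infinity together, and $\alpha$ must lie in a certain dense open subset of $(n,\infty)$. The saving comes from the linearization of unipotent orbits and from the size of the Arakelov class group.
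\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main Result}

Let $\F$ be a number field of degree $r$ and absolute discriminant $D$. Let $\pi$ be a unitary cuspidal representation of $\GL_n$ over $\F$, of level $\vq_{\pi}$. The arithmetic conductor of $L(s,\pi)$ is
$$ \Cond(\pi)=D^n\,\Nr(\vq_{\pi}). $$
For $\pi_{\infty}$ bounded, the convex bound reads $L(1/2,\pi)\ll\Cond(\pi)^{1/4+\epsilon}$. One would like to save a power of the conductor however $\pi$ ramifies. The following is known.
\begin{itemize}
\item[(1)] For $n=2$, a varying central character was first treated by Duke, Friedlander and Iwaniec \cite{DFI02}. Michel and Venkatesh \cite{MV10} settled the general case over a fixed field. Wu \cite{Wu} made their exponent explicit. Yang \cite{Ya26} reached the saving $1/120$, with an implied constant polynomial in $D$.
\item[(2)] For $n\geq3$, the known power savings require local components of a special shape. Examples are the twist and spectral aspects on $\GL_3$ \cite{Mu15,BB20}, archimedean parameters of uniform size on $\GL_n$ \cite{Ne21}, their $\vp$-adic analogues on unitary groups \cite{HN23}, and certain symmetric squares \cite{Mit26}. The level aspect is open even for general $\GL_4\times\GL_2$ convolutions \cite[\S1.2]{AB26}.
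\item[(3)] With no local hypothesis, Soundararajan and Thorner \cite{ST19} save a small power of $\log\Cond(\pi)$.
\end{itemize}
To our knowledge, for $n\geq3$ no power saving has been obtained for general newforms of a given level, over any field or in any hybrid range. We obtain one in every rank, in ranges where the discriminant is a power of the conductor.

Throughout, $T$ is an upper bound for the archimedean analytic conductors of the representations considered.

\begin{theorem}\label{MainThm}
Fix $n,m\geq1$, $r\geq2$ and a rational number $\beta>n$. There is $c>0$ such that for every $0<c'<c$ there is $\delta>0$ with the following property. Let $\F$ be any field of degree $r$. Let $\pi$ and $\pi'$ be unitary cuspidal representations of $\GL_n$ and $\GL_m$ over $\F$, with $\pi'$ spherical at every place. If
$$ D^{\beta+c'}\leq\Cond(\pi)\leq D^{\beta+c}, $$
then
$$ L(1/2,\pi\times\pi')\ll\Cond(\pi)^{m/4-\delta}. $$
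The implied constant depends only on $n,m,r,\beta,c'$ and $T$.
\end{theorem}

The conductor of $\pi\times\pi'$ is $\Cond(\pi)^m$, so this bound is subconvex in the level and the discriminant jointly. If $\F$ has enough small primes, the range extends to both sides of $\beta$.

\begin{theorem}\label{SecondThm}
Fix $n,r,\beta$ as above and $\sigma_0<1$. There are $c,\delta>0$ such that
$$ L(1/2,\pi)\ll_{n,r,\beta,\sigma_0,T}\Cond(\pi)^{1/4-\delta} $$
whenever $D^{\beta-c}\leq\Cond(\pi)\leq D^{\beta+c}$ and $\zeta_{\F}(s)\neq0$ for $\Re s>\sigma_0$.
\end{theorem}

\begin{remark}
Such a zero-free half-plane has been announced for abelian fields in \cite{Op26}, and for all number fields in \cite{Liu26}. It would give a stronger bound for Hecke characters of finite order. Theorem \ref{MainThm} does not use it.
\end{remark}

\begin{remark}
These theorems fall short of the full analogue of \cite{MV10} for $\GL_n$. They say nothing over a fixed field, and they are not uniform in $\pi_{\infty}$. The constant $c$ is very small and depends on $\beta$, so the admissible intervals need not cover $(n,\infty)$. The implied constants are ineffective, because we use the Brauer--Siegel theorem.
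\end{remark}

\begin{corollary}
For $n\geq1$ and $r\geq2$ there is a dense open set $\mathcal U\subset(n,\infty)$ with the following property. For each compact $I\subset\mathcal U$ there is $\delta>0$ such that $L(1/2,\pi)\ll_{n,r,I,T}\Cond(\pi)^{1/4-\delta}$ whenever $\log\Cond(\pi)/\log D\in I$.
\end{corollary}
\begin{proof}
Take $\pi'$ trivial, and let $\mathcal U$ be the union of the intervals $(\beta,\beta+c)$ of Theorem \ref{MainThm}.
\end{proof}

\begin{corollary}
Fix $n$, $r\geq2$, $J$ and $\sigma_0<1$. There is $\delta>0$ such that $L(1/2,\pi)\ll_{n,r,J,\sigma_0,T}\Cond(\pi)^{1/4-\delta}$ whenever $\vq_{\pi}\neq(1)$, $\Cond(\pi)=p^j$ with $p$ prime and $j\leq J$, and $\zeta_{\F}(s)\neq0$ for $\Re s>\sigma_0$.
\end{corollary}
\begin{proof}
Here $D$ is a power of $p$. So $\log\Cond(\pi)/\log D$ is one of finitely many rational numbers greater than $n$, and Theorem \ref{SecondThm} applies.
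\end{proof}

\subsection{Geometric Intuition of the Method}

Take $\pi'$ trivial and write $\beta=k/a$. We study $L(1/2,\pi)^{ak}$ as the Rankin--Selberg convolution of $a$ copies of $\pi$ with an Eisenstein series $\varphi$ on $\GL_k$. The relevant sums have length $X=\Cond(\pi)^{ak/2}$.

From the Hecke eigenvalues of $\pi$ we build a Whittaker series $\Psi$ on $\GL_k$. It is a function of a rank $k$ lattice $\Lambda$ over the integers of $\F$ and of a short vector $v\in\Lambda$. The period to be bounded is
$$ \int\varphi(\Lambda)\sum_{v}\Psi(\Lambda,v)\,d\Lambda, $$
and the Cauchy--Schwarz inequality in $(\Lambda,v)$ gives the convex bound. A typical lattice has $N=XD^{-k^2/2}$ short vectors. The hypothesis of Theorem \ref{MainThm} makes $N$ a small positive power of $D$. Since $\varphi$ does not depend on $v$, we win if $\Psi$ is carried by few of these vectors.

By Poisson summation, $\Psi(\Lambda,v)$ vanishes unless $vw=0$ for some short covector $w\neq0$. Only the level of $\pi$ enters this step, which is why the local types play no role. The product $vw$ has about $D^{1/2}$ possible values, so for most lattices there is no such pair $(v,w)$.

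It remains to exclude that $\varphi$ and $\Psi$ both concentrate on lattices with many such pairs. We show that $\Psi$ is a sum of functions invariant under the transvections $1+twv$. Along their orbits, any linear relation of small height is either rare or invariant. Invariance under many transvections forces $\Lambda$ to carry an alternating form of small height. Such a form survives only a few twists of $\Lambda$ by the Arakelov class group, whereas $|\varphi|$ is invariant under all of them.

Several ingredients have precedents. The period is of the type introduced by Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS83}. Our use of the mirabolic group is close in spirit to Venkatesh's large sieve \cite{Ve06}. Eisenstein wave packets with prescribed zeros are used by Nelson \cite{Ne21}. The alternative ``rare or invariant'' is the linearization principle of Dani and Margulis \cite{DM93}.

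\subsection{Organization of the Paper}

In \S2 we fix notation, list the quoted results, and deduce Theorem \ref{MainThm} from three propositions. The local data are chosen in \S3. The three propositions are proved in \S4. Two lemmas used there, and the proof of Theorem \ref{SecondThm}, are in \S5.

\section{Preliminaries and First Reductions}

\subsection{Notations and Conventions}

\subsubsection{Parameters}
Write $\beta=k/a$. After multiplying $k$ and $a$ by a common integer, we may assume
$$ k=bm\ \ (b\in\mathbb N),\qquad k\geq d+3,\quad\text{where } d:=an. $$
Put
$$ \Pi=\boxplus_{l=1}^{a}\ \pi|\cdot|^{il},\qquad \vq=\vq_{\pi}^a,\qquad Q=\Cond(\pi)^a=D^d\Nr(\vq),\qquad X=Q^{k/2}. $$
The local components of $\Pi$ are irreducible, unitary and generic, and $\Pi$ has level $\vq$. We always have $\Cond(\pi)>D^n$, so $\vq\neq(1)$.

A small $\eta>0$ is chosen at the end, and $\epsilon>0$ is arbitrarily small in terms of $\eta$. Exponents written $O(\cdot)$ depend only on $n,m,k,r$. Other implied constants may also depend on $T,\eta,\epsilon$. Since $\Cond(\pi)=D^{O(1)}$, we may assume that $D$ is large.

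\subsubsection{Groups and Measures}
Let $\vo,\vd,\A$ be the integers, the different and the adeles of $\F$. Let $\partial$ be a finite idele generating $\vd$. Let $\psi$ be the standard character of $\F\backslash\A$, and put $\psi^0(x)=\psi(\partial^{-1}x)$.

The group $\gp G=\GL_k$ acts on rows $V=\F^k$ and on columns $V^*$. We embed $\GL_i$ in its upper left corner. In $\GL_i$, let $\gp N_i$ be the upper unipotent group, $\gp K_i$ the standard maximal compact subgroup, and $\gp P_i$ the stabilizer of $e_i=(0,\dots,0,1)$. We drop the index when $i=k$. Let $\gp U_i\subset\gp G$ be the unipotent radical of type $(i,1,\dots,1)$. Let $n_i(x)$ be the unipotent matrix with $x\in\A^i$ at the top of column $i+1$. The characters $\psi,\psi^0$ extend to $\gp N(\A)$ as usual.

Haar measures give volume $1$ to $\widehat\vo$, $\widehat\vo^{\times}$ and $\gp K_i$. They are the usual ones at infinity, and are combined by the Iwasawa decomposition. Quotients by discrete groups carry the quotient measure, so $\F\backslash\A$ has volume $\asymp D^{1/2}$. Fourier coefficients and constant terms, however, are taken with probability measures. Put
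$$ \mathbf v=D^{k(k-1)/4}\asymp{\rm vol}(\gp N(\F)\backslash\gp N(\A)),\qquad \cV_i=D^{3i(i-1)/4+i/2},\qquad \cV=\cV_k=\mathbf vD^{k^2/2}. $$
Let $\tau=\diag(\partial^{k-1},\dots,\partial,1)$, and let $\delta_{\gp B}$ be the modulus character of the Borel subgroup. The map
$$ W\longmapsto W^{\natural},\qquad W^{\natural}(g)=\delta_{\gp B}(\tau)^{-1/2}W(\tau g), $$
turns $\psi^0$-equivariant functions into $\psi$-equivariant ones. It preserves $L^2$-norms on $\gp N(\A)\backslash\gp G(\A)$. We use the same notation on each $\GL_i$.

\subsubsection{Lattices}
To $g\in\gp G(\A)$ we attach
$$ \Lambda_g=\{v\in V: vg_{\fin}\in\widehat\vo^k\},\qquad \Lambda_g^*=\{w\in V^*: g_{\fin}^{-1}w\in\partial^{-1}\widehat\vo^k\}, $$
with lengths $\|vg_{\infty}\|$ and $\|g_{\infty}^{-1}w\|$. These are Euclidean $\mathbb Z$-lattices of rank $kr$, dual under ${\rm Tr}(vw)$, and $\covol(\Lambda_g)\asymp D^{k/2}|\det g|$. For a lattice $\Lambda$ of rank $kr$ put
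$$ \theta_Z(\Lambda)=\#\{x\in\Lambda\setminus\{0\}:\|x\|^{kr}\leq Z\,\covol(\Lambda)\}. $$

\subsection{Quoted Results}

\begin{itemize}
\item[(Q1)] \emph{$L$-functions.} The local exponents of $\pi$ and $\pi'$ are at most some $\theta=\theta(n,m)<1/2$ at every place \cite{LRS99,MS04}. By Li's theorem \cite{Li10}, $L(1+\epsilon,\pi\times\widetilde\pi)\ll\Cond(\pi)^{\epsilon}$ uniformly in fields of degree $r$, and likewise for $\pi'$. Let $\Lambda(s)=\Lambda(1-s)$ be the completed $L$-function of $\pi'\times\widetilde\pi'$, including the factor $D^{m^2s/2}$. The function $L(s,\pi\times\pi')$ is entire, since $\pi$ is ramified and $\pi'$ is not. The Phragm\'en--Lindel\"of principle gives, for $0\leq\Re s\leq1$,
\begin{equation}\label{Convex}
\Cond(\pi)^{m(s-1)/2}L(s,\pi\times\pi')\ll D^{\epsilon}(1+|s|)^{O(1)},\qquad s(s-1)\Lambda(s)\ll D^{m^2/2+\epsilon}(1+|s|)^{O(1)}.
\end{equation}

\item[(Q2)] \emph{Non-divergence} \cite[Theorem 5.2]{KM98}. Let $u(x)$ be a one-parameter unipotent subgroup of $\SL_M(\R)$. Let $\Lambda\subset\R^M$ be a lattice whose $u$-invariant rational subspaces all have covolume $\geq1$. Then the set of $x>0$ for which $u(x)\Lambda$ has a nonzero vector of length $\leq\varepsilon$ has upper density $\ll_M\varepsilon^{1/M^2}$. The hypothesis of the cited theorem holds on all long intervals $[0,x_0]$: only finitely many rational subspaces have covolume $<1$, and the covolume of a non-invariant one is unbounded along the orbit.

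\item[(Q3)] \emph{Transvections} \cite[Theorem 1.4]{Ka90}. In characteristic $0$, a connected, absolutely irreducible algebraic subgroup of $\SL(E)$ which contains a transvection is $\SL(E)$ or the symplectic group of a non-degenerate alternating form on $E$.

\item[(Q4)] \emph{Tensor products} \cite{An11,BC13}. Let $E$ be an $\F$-vector space with norms given by an $\vo$-lattice and by Hermitian metrics at infinity. For a subspace $W$ with basis $x_1,\dots,x_j$, put $\Ht(W)=\prod_{\upsilon}\|x_1\wedge\dots\wedge x_j\|_{\upsilon}$, the product running over all places with normalized absolute values. If $\Ht(W)\geq H^{\dim W}$ for all $W\subset E$, then $\Ht(W)\gg_{r,\dim E}H^{2\dim W}$ for all $W\subset E\otimes_{\F}E$.

\item[(Q5)] \emph{Class groups.} We have ${\rm vol}(\F^{\times}\backslash\A^{(1)})\gg D^{1/2-\epsilon}$ by the Brauer--Siegel theorem. We have $|{\rm Cl}(\F)[2]|\ll D^{1/2-1/(2r)+\epsilon}$ by \cite[Theorem 1.1]{BST20}.
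\end{itemize}
We put $\sigma=(1/2-\theta)/3$.

\subsection{Wave Packets of Eisenstein Series}

For $s\in\C^b$ write $\Sigma s=s_1+\dots+s_b$. Let $W_s$ be the spherical $\overline{\psi^0}$-Whittaker function of $\boxplus_i\pi'|\cdot|^{s_i}$. At the finite places it takes the value $1$ at the identity. At infinity it is the Jacquet integral completed by the usual gamma factors. It is entire and symmetric in $s$, and of moderate growth in vertical strips.

Let $\phi'\in\pi'$ be the spherical vector whose Whittaker coefficient is the corresponding function $W_0^{\natural}$ on $\GL_m$. The residue of the Rankin--Selberg integral and \eqref{Convex} give $\|\phi'\|^2\ll\cV_mD^{\epsilon}$.

Let ${\rm E}^*(g;s)$ be the spherical Eisenstein series induced from $\otimes_i\phi'|\det|^{s_i}$, multiplied by $\prod_{i<l}\Lambda(1+s_i-s_l)$. Put
$$ \cD(s)=\prod_{i\neq l}(s_i-s_l)(1+s_i-s_l). $$
For $h$ entire, symmetric and rapidly decreasing in vertical strips, define
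$$ \varphi_h(g)=\int\cD(s)h(s)\,{\rm E}^*(g;s)\,\frac{ds}{(2\pi i)^b}, $$
with the contour in the region of absolute convergence. The factor $\cD$ cancels the poles of the functions $\Lambda$. Hence $\varphi_h$ is a rapidly decreasing pseudo-Eisenstein series. We use three standard formulas of Langlands and Shahidi; see \cite[Chapter 7]{Sh10} and \cite[II.1.7, II.2.1]{MW95}.
\begin{itemize}
\item[(E1)] The $\overline\psi$-Whittaker coefficient of ${\rm E}^*(\cdot\,;s)$ is $\gamma D^{(k-1)m\Sigma s/2}W_s^{\natural}$, where $|\gamma|\asymp1$ and $\gamma$ does not depend on $s$. The power of $D$ results from conjugating the Jacquet integral by $\tau$.
\item[(E2)] The constant term of ${\rm E}^*$ along the parabolic of type $(k-j,j)$ vanishes unless $m\mid j$. In that case, divided by the square root of the modulus character, it equals
$$ \sum_{|I|=j/m}\ \prod_{i\notin I,\ l\in I}\Lambda(1+s_i-s_l)\cdot{\rm E}^*(g_1;s_{I^c})\,{\rm E}^*(g_2;s_I). $$
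\item[(E3)] We have $\|\varphi_h\|^2\asymp D^{m^2b(b-1)/4}\|\phi'\|^{2b}\int_{\Re s=0}|\cD h|^2\prod_{i\neq l}\Lambda(1+s_i-s_l)\,|ds|$. By \eqref{Convex},
$$ \|\varphi_h\|^2\ll\cV_kD^{\epsilon}\int_{\Re s=0}|h(s)|^2(1+|s|)^{O(1)}|ds|. $$
\end{itemize}

Fix $\omega\in C_c^{\infty}(-1,1)$ equal to $1$ on $[-1/2,1/2]$, and put $q(u)=\int\omega(x/(\eta\log D))e^{ux}dx$. Let $y$ lie in the box
$$ \mathcal B=\{y\in\C^b:\ \Re y_i=1-\sigma,\ |\Im y_i|\leq1\}. $$
Let $h_y$ be the symmetrization of $\prod_iq(s_i-y_i)$. For $|\Re s_i|\leq2$ it is $O_B(D^{O(\eta)}(1+|s|)^{-B})$ for every $B$. Given $N\geq1$, our wave packet is
$$ \varphi=\varphi_h,\qquad h(s)=\Delta^{-\Sigma s/b}h_y(s),\qquad\Delta=D^{-k/2}N^{-1}. $$
The function $|\varphi|$ is invariant under the central subgroup $\A^{(1)}$. Integrating first in the direction $(1,\dots,1)$ shows that $\varphi$ is supported on
$$ \Omega=\{g\in\gp G(\A):D^{-k\eta}\leq|\det g|/\Delta\leq D^{k\eta}\}. $$

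\begin{proposition}\label{MassProp}
For every fractional ideal $\vb$ and $D^{-1}\leq Z\leq1$, we have
$$ \int|\varphi|^2\ll\cV D^{O(\eta)},\qquad \int|\varphi(g)|^2\left(\theta_Z(\Lambda_g)+\theta_Z(\vb\Lambda_g^*)\right)dg\ll\cV Z^{1/k}D^{O(\eta)}, $$
the integrals being over $\gp G(\F)\backslash\gp G(\A)$.
\end{proposition}

\subsection{Proof of Main Result: First Reduction}\label{Reduction}

Fix a constant $C_0$ and a fractional ideal $\vb$ with $N^{-3k}\leq\Nr(\vb)\leq N^{3k}$. Define the sets of short vectors and short covectors
$$ S(g)=\{0\neq v\in\Lambda_g:\|vg_{\infty}\|\leq C_0\},\qquad S^{\vee}(g)=\{0\neq w\in\vb\Lambda_g^*:\|g_{\infty}^{-1}w\|\leq N^{3k}\}. $$
For $vw=0$ put $u_{v,w}(t)=1+t\,wv$.

\begin{definition}
A measurable function $\Psi$ on $\gp P(\F)\backslash\gp G(\A)$ is \emph{thin of mass $\cM$} if it has the following properties.
\begin{itemize}
\item[(1)] $\int_{\gp P(\F)\backslash\Omega}|\Psi|^2\leq\cM$, and $\Psi(g)=0$ unless $e\in S(g)$.
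\item[(2)] $\Psi=\sum_w\Psi_w$, the sum running over nonzero $w\in V^*$ with $ew=0$. Here $\Psi_{\gamma w}(\gamma g)=\Psi_w(g)$ for $\gamma\in\gp P(\F)$, and $\Psi_w(g)=0$ unless $w\in S^{\vee}(g)$.
\item[(3)] $\Psi_w$ is left invariant under $u_{e,w}(\A)$, and $\int_{\gp P(\F)\backslash\Omega}\sum_w|\Psi_w|^2\leq N^{3k}\cM$.
\end{itemize}
\end{definition}

The next proposition contains the saving. It does not involve $\pi$.

\begin{proposition}\label{MainIneq}
There is $c_0=c_0(k,r)>0$ such that, for $D^{2k\eta}\leq N\leq D^{c_0}$ and $\Psi$ thin of mass $\cM$,
$$ \Big|\int_{\gp P(\F)\backslash\gp G(\A)}\Psi\varphi\,\Big|^2\ll\cM\,\cV\,N^{1-1/k^2}D^{O(\eta)}. $$
\end{proposition}

Put $\cL(s)=Q^{m(s-1)/2}L(s,\Pi\times\pi')$.

\begin{proposition}\label{TestProp}
Suppose $N=XD^{-k^2/2}\geq D^{2k\eta}$, and let $\vb=\vd^{k-d}\vq^{-1}$, so that $\Nr(\vb)=N^{-2/k}$. For some $C_0\ll1$ there is a function $\Psi$, thin of mass $O(\mathbf vXD^{O(\eta)})$, such that
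\begin{equation}\label{Period}
\int_{\gp P(\F)\backslash\gp G(\A)}\Psi\varphi=\gamma'\,\mathbf vX\int_{\Re s_i=1-\sigma}h_y(s)\,\cD(s)\cZ(s)\prod_{i=1}^b\cL(s_i)\,\frac{ds}{(2\pi i)^b},\qquad|\gamma'|\asymp1.
\end{equation}
The function $\cZ$ does not depend on $y$. It is symmetric, holomorphic and $O(1)$ for $1-2\sigma\leq\Re s_i\leq2$. Moreover $|\cD\cZ|\gg1$ on $\mathcal B$, outside a subset of relative measure at most $2^{-b-1}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{MainThm}]
If $\Cond(\pi)=D^{\alpha}$, then $N=XD^{-k^2/2}=D^{ak(\alpha-\beta)/2}$. We take $c=2c_0/(ak)$, and $\eta$ small in terms of $c'$. Put $H(s)=\cD(s)\cZ(s)\prod_i\cL(s_i)$. This function is symmetric, and $\cV N=\mathbf vX$. So the last two propositions give
\begin{equation}\label{Smoothed}
\int_{\Re s_i=1-\sigma}\prod_iq(s_i-y_i)\,H(s)\,\frac{ds}{(2\pi i)^b}\ll N^{-1/(2k^2)}D^{O(\eta)}\qquad(y\in\mathcal B).
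\end{equation}

Integration by parts gives $q(u)=(q_+(u)-q_-(u))/u$, where $q_{\pm}$ comes from the part of $\omega'$ supported in $\pm[1/2,1]$. We have $q_{\pm}(0)=1$, and $q_{\pm}(u)\ll_BD^{-\eta\sigma/2}(1+|u|)^{-B}$ on $\Re u=\mp\sigma$. By \eqref{Convex}, $H(s)\ll D^{\epsilon}(1+|s|)^{O(1)}$ for $1-2\sigma\leq\Re s_i\leq1$. In each variable in turn, shift the term with $q_-$ to the right and the term with $q_+$ to the left. The left side of \eqref{Smoothed} becomes $H(y)+O(D^{\epsilon-\eta\sigma/2})$. Hence $H\ll D^{-\delta_1}$ on $\mathcal B$, with $\delta_1=\eta\sigma/3$.

Let $E$ be the set of $t\in[-1,1]$ with $|\cL(1-\sigma+it)|>D^{-\delta_1/(2b)}$. If $E$ had measure $\geq1$, then $E^b$ would meet the set where $|\cD\cZ|\gg1$. This contradicts the bound for $H$ when $D$ is large. So $E$ has measure less than $1$.

Put $\cL_1(s)=\Cond(\pi)^{m(s-1)/2}L(s,\pi\times\pi')$. Then $|\cL(s)|=\prod_{l=1}^a|\cL_1(s+il)|$. It follows that $|\cL_1|\leq D^{-\delta_1/(2ab)}$ on a subset of measure at least $1/a$ of the segment $\Re s=1-\sigma$, $|\Im s|\leq a+1$. In the strip $0\leq\Re s\leq1-\sigma$, the harmonic measure of this subset at $1/2$ is bounded below in terms of $a$ and $\sigma$. The subharmonicity of $\log|\cL_1|$ and \eqref{Convex} now give $\cL_1(1/2)\ll D^{-\delta_2}$ for some $\delta_2>0$. This is the theorem.
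\end{proof}

\section{Local Choices and Estimations}

We construct a function $\cW=\cW_{\infty}\prod_{\vp}\cW_{\vp}$ on $\gp G(\A)$ which is right $\gp K$-invariant and left $(\gp N(\A),\psi^0)$-equivariant.

\subsection{Non-Archimedean Places}

Let $s_{\lambda}(\Pi_{\vp})$ be the Schur polynomial in the inverse roots of $L(s,\Pi_{\vp})^{-1}$. For $\lambda\in\mathbb Z^k$ define
$$ \cW_{\vp}(\varpi^{\lambda})=\delta_{\gp B}(\varpi^{\lambda})^{1/2}s_{\lambda}(\Pi_{\vp})\quad\text{if }\lambda_1\geq\dots\geq\lambda_d\geq0=\lambda_{d+1}=\dots=\lambda_k, $$
and $\cW_{\vp}(\varpi^{\lambda})=0$ otherwise.

Let $W_{\Pi,\vp}$ be the new vector in the $\psi^0$-Whittaker model of $\Pi_{\vp}$, with value $1$ at the identity. It is invariant under $\gp K_1(\vq)_{\vp}=\{\kappa\in\GL_d(\vo_{\vp}):e_d\kappa\equiv e_d\bmod\vq\}$. Let $\Phi_{\vp}$ be the indicator function of $e_d+\vq\vo_{\vp}^d$.

\begin{lemma}\label{LocNA}
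\begin{itemize}
\item[(1)] For $h\in\GL_d(\F_{\vp})$, the value $\cW_{\vp}(h)$ is a constant multiple of
$$ |\det h|^{(k-d)/2}\int_{\GL_d(\vo_{\vp})}W_{\Pi,\vp}(h\kappa)\Phi_{\vp}(e_dh\kappa)\,d\kappa. $$
\item[(2)] For $\Re s_i=2$ we have $\int_{\gp N\backslash\gp G}\cW_{\vp}W_{s,\vp}=\prod_iL(s_i,\Pi_{\vp}\times\pi'_{\vp})$.
\item[(3)] We have $\prod_{\vp}\int_{\gp N\backslash\gp G}|\cW_{\vp}|^2|\det|^{1+\epsilon}\ll D^{\epsilon}$.
\end{itemize}
\end{lemma}
\begin{proof}
For $\vp\nmid\vq$, part (1) is Shintani's formula \cite{Sh76}. For $\vp\mid\vq$, the integral at $h=\varpi^{\lambda}$ vanishes unless $\lambda_d=0$. In that case it equals ${\rm vol}(\gp K_1(\vq)_{\vp})W_{\Pi,\vp}(\varpi^{\lambda})$. By \cite{Ma13,Mi14}, these values of the new vector are again given by Shintani's formula with $s_{\lambda}(\Pi_{\vp})$. Also $s_{\lambda}(\Pi_{\vp})=0$ for $\lambda_d>0$, since the local factor has degree less than $d$. This proves (1).

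Part (2) is Cauchy's identity. The same identity evaluates the factors in (3). For $\vp\nmid\vq$ the factor is $L(1+\epsilon,\Pi_{\vp}\times\widetilde\Pi_{\vp})\leq L(1+\epsilon,\pi_{\vp}\times\widetilde\pi_{\vp})^{a^2}$. For $\vp\mid\vq$ it is $O(1)$, because $\theta<1/2$. Now apply (Q1).
\end{proof}

\subsection{Archimedean Places}

Let $\gp T$ be the torus of matrices $t=\diag(t_{d+1}1_{d+1},t_{d+2},\dots,t_k)$. Take three data:
\begin{itemize}
\item a function $\vartheta\in C_c^{\infty}$ on the positive elements of $\gp T(\F_{\infty})$;
\item a $\gp K_{d,\infty}$-finite Whittaker function $W_{\Pi,\infty}$ of $\Pi_{\infty}$;
\item a Schwartz function $\Phi_{\infty}$ on $\F_{\infty}^d$ whose Fourier transform has compact support.
\end{itemize}
For $u\in\gp U_d(\F_{\infty})$, $h\in\GL_d(\F_{\infty})$ and $\kappa'\in\gp K_{\infty}$, put
$$ \cW_{\infty}(uht\kappa')=\psi(u)\vartheta(t)|\det h|^{(k-d)/2}\int_{\gp K_{d,\infty}}W_{\Pi,\infty}(h\kappa)\Phi_{\infty}(e_dh\kappa)\,d\kappa. $$
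Let $\cZ(s)=\int_{\gp N\backslash\gp G}\cW_{\infty}W_{s,\infty}$.

\begin{lemma}\label{LocA}
The data can be chosen so that $\int|\cW_{\infty}|^2|\det|^z\ll1$ for $1\leq z\leq2$, and so that $\cZ$ has the properties stated in Proposition \ref{TestProp}. The supports of $\vartheta$ and $\widehat\Phi_{\infty}$ are bounded in terms of $n,m,k,r,T$.
\end{lemma}
\begin{proof}
The first integral is $\ll\int_{\gp N_d\backslash\GL_d}|W_{\Pi,\infty}(h)\Phi_{\infty}(e_dh)|^2|\det h|^zdh$. This converges for $z\geq1$ by \cite{JS81}.

Let $\Phi^0_{\infty}$ be the standard Gaussian. On the support of $\cW_{\infty}$ we have $\Phi^0_{\infty}(eg)\gg1$. Hence
$$ |\cZ(s)|^2\ll\int|\cW_{\infty}|^2|\det|\cdot\int|W_{s,\infty}(g)|^2\Phi^0_{\infty}(eg)|\det g|^{-1}dg. $$
By Stade's formula \cite{St02}, the last integral is a product of gamma factors. Their arguments have real part at least $-1+2(1-2\sigma)-2\theta=2\sigma$. So $\cZ$ is holomorphic and bounded in the stated region. It is symmetric because $W_s$ is.

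Fix $s$, and suppose that $\cZ(s)=0$ for all data. By density, the same holds for all smooth $W_{\Pi,\infty}$ and all Schwartz $\Phi_{\infty}$. The restrictions of the functions $W_{\Pi,\infty}$ to $\gp P_d$ include $C_c^{\infty}(\gp N_d\backslash\gp P_d,\psi)$ by \cite{Ja10}. Letting $\vartheta$ and $\Phi_{\infty}$ concentrate at points, we find $W_{s,\infty}(ht)=0$ for all $h,t$, which is absurd. So we can arrange that $\cZ$ does not vanish identically. Then $\cD\cZ\neq0$ almost everywhere on $\mathcal B$, and $|\cD\cZ|$ is bounded below on a compact subset of relative measure greater than $1-2^{-b-1}$.

It remains to check uniformity. The pairs $(\pi_{\infty},\pi'_{\infty})$ of generic unitary representations with conductors $\leq T$ and exponents $\leq\theta$ lie in finitely many compact families of induced representations. The Whittaker function of a fixed $\gp K$-finite section is continuous in the parameters, with locally uniform majorants \cite{Ja04,Ja09}. So the data chosen at one point work in a neighborhood of it, and finitely many choices suffice.
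\end{proof}

\section{Global Estimations}

\subsection{Mass of the Wave Packet}

\begin{proof}[Proof of Proposition \ref{MassProp}]
The first bound is (E3).

For the second, note that $\vb\Lambda_g^*$ is isometric to $\Lambda_{z\,{}^tg^{-1}}$ for a fixed idele $z$. Up to a constant of modulus $1$, the function $\varphi({}^tg^{-1})$ is the wave packet attached to $\widetilde\pi'$ and $h(-s)$. Also $|\varphi|$ is invariant under $\A^{(1)}$, and $\theta_Z$ is invariant under dilations. So it suffices to treat $\theta_Z(\Lambda_g)$, and we may change $\Delta$ at will. We take $\Delta=D^{-k/2-k\eta}Z^{-1}$. On the support of $\varphi$ we then have $\theta_Z(\Lambda_g)\ll\sum_{v\neq0}\Phi^0(vg)$, where $\Phi^0=\Phi^0_{\infty}\otimes\mathbf 1_{\widehat\vo^k}$.

Unfold the sum over $v$, and apply Parseval's identity to the columns $k,k-1,\dots$ in turn. This gives
$$ \int|\varphi|^2\theta_Z(\Lambda_g)\ll\Delta^{-1}D^{O(\eta)}\sum_{j=1}^kM_j, $$
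$$ M_j=D^{k_1j/2+j(j-1)/4}\int_{\GL_{k_1}(\F)\backslash\GL_{k_1}(\A)}\int_{\gp N_j(\A)\backslash\GL_j(\A)}|\varphi^{(j)}(g_1,g_2)|^2\Phi^0(e_jg_2)|\det g_1\det g_2|\,dg_2dg_1. $$
Here $k_1=k-j$. The function $\varphi^{(j)}$ is the Whittaker coefficient in $g_2$ of the normalized constant term of type $(k_1,j)$. It vanishes unless $m\mid j$.

Write $s=(s',s'')$ with $s''\in\C^{j/m}$. The product $\cD(s)\prod\Lambda(1+s'_i-s''_l)$ is entire. So after shifting contours, all the terms of (E2) give the same integral. By (E1), $\varphi^{(j)}$ is a bounded multiple of
$$ \int_{\Re s''_l=\eta}\varphi_{h_{s''}}(g_1)\,D^{(j-1)m\Sigma s''/2}\,W_{s''}^{\natural}(g_2)\,ds'',\qquad h_{s''}(s')=\frac{\cD(s)}{\cD(s')}\,h(s)\prod_{i,l}\Lambda(1+s'_i-s''_l). $$

We apply Minkowski's inequality in $s''$. The weight $|\det g_1|$ moves the line of integration in (E3) to $\Re s'_i=-1/2$. On that line, \eqref{Convex} gives
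$$ |h_{s''}(s')|^2\ll_B\Delta^{k_1/k}D^{k_1j+O(\eta)}(1+|s|)^{-B}. $$
The integral over $g_2$ is an unramified Rankin--Selberg integral at real part $1+2\eta$, multiplied by the factor $D^{j(j-1)/2}$ coming from $\det\tau$. By (Q1) and Stade's formula it is $O(D^{j(j-1)/2+O(\eta)})$. Altogether,
$$ M_j\ll D^{3k_1j/2+3j(j-1)/4+O(\eta)}\,\cV_{k_1}\Delta^{k_1/k}=D^{3k(k-1)/4+O(\eta)}Z^{-k_1/k}. $$
Thus $\Delta^{-1}M_j\ll\cV Z^{j/k}D^{O(\eta)}$, and $j\geq1$.
\end{proof}

\subsection{The Test Function}

Define
$$ f_{d+1}(g)=\sum_{\gamma\in\gp N_d(\F)\backslash\GL_d(\F)}\cW^{\natural}(\gamma g),\qquad f_{i+1}(g)=\sum_{\gamma\in\gp P_i(\F)\backslash\GL_i(\F)}f_i(\gamma g)\quad(d+1\leq i<k). $$
Our test function is $\Psi=f_k$, so that $\Psi(g)=\sum_{\gamma\in\gp N(\F)\backslash\gp P(\F)}\cW^{\natural}(\gamma g)$. These series converge absolutely, since $\cW$ is majorized by a gauge \cite{JS81}. The function $f_i$ is left $\gp P_i(\F)$-invariant and left $(\gp U_i(\A),\psi)$-equivariant.

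\begin{lemma}\label{Support}
If $f_{d+1}(g)\neq0$, there is a column $w={}^t(w_1,\dots,w_d,1,0,\dots,0)\in\vd^{k-d}\vq^{-1}\Lambda_g^*$ with $\|g_{\infty}^{-1}w\|\ll1$.
\end{lemma}
\begin{proof}
Put $\tau'=\diag(\partial^d,\dots,\partial)\in\GL_d(\A)$, and
$$ W_{\Pi}(h)=W_{\Pi,\infty}(h_{\infty})\prod_{\vp}W_{\Pi,\vp}(\tau'h_{\vp}),\qquad\Phi(\xi)=\Phi_{\infty}(\xi_{\infty})\prod_{\vp}\Phi_{\vp}(\partial\xi_{\vp}). $$
The Eisenstein series attached to $\Pi$ lies on the unitary axis, so it is holomorphic. Its Whittaker coefficient is nonzero by Shahidi's formula, since $L(s,\pi\times\widetilde\pi)$ has no pole at $1+il$ for $l\neq0$. Hence there is a $\gp K_1(\vq)$-invariant automorphic form $\phi\in\Pi$ with Whittaker coefficient $W_{\Pi}$.

Fix $\vp\mid\vq$. Let $\mathcal S$ be the set of $h\in\GL_d(\A)$ with $h_{\vp}\in\F_{\vp}^{\times}\gp P_d(\F_{\vp})\gp K_1(\vq)_{\vp}$. We claim that for $0<j<d$ the constant term of $\phi$ of type $(d-j,j)$ vanishes on $\mathcal S$. By the Iwasawa decomposition in $\gp P_d(\F_{\vp})$, we may assume $h_{\vp}=\diag(h_1,h_2)$. As a function on $\GL_{d-j}$, the constant term lies in a sum of representations induced from twists of $\pi$ by powers of $|\cdot|$. It is also right invariant under $\GL_{d-j}(\vo_{\vp})\subset\gp K_1(\vq)_{\vp}$. As $\pi_{\vp}$ is ramified, the constant term is zero.

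The set $\mathcal S$ is left $\gp P_d(\A)$-invariant. The usual Fourier expansion therefore gives $\phi(h)=\sum_{\gamma\in\gp N_d(\F)\backslash\gp P_d(\F)}W_{\Pi}(\gamma h)$ on $\mathcal S$. Now $\Phi(e_dh)\neq0$ implies $h\in\mathcal S$, and $\Phi(0)=0$. So for all $h\in\GL_d(\A)$ and $x\in\A^d$,
\begin{equation}\label{Theta}
\sum_{\gamma\in\gp N_d(\F)\backslash\GL_d(\F)}\psi(e_d\gamma x)W_{\Pi}(\gamma h)\Phi(e_d\gamma h)=\phi(h)\sum_{\xi\in\F^d}\Phi(\xi h)\psi(\xi x).
\end{equation}

Write $g=u\,n_d(x)\,h\,t\,\kappa'$ with $u\in\gp U_{d+1}(\A)$, $t\in\gp T(\A)$ and $\kappa'\in\gp K$. Suppose $f_{d+1}(g)\neq0$. Then $t_{\infty}$ lies in a fixed compact set, and we may take $t_{i,\fin}=\partial^{i-k}$. By Lemma \ref{LocNA} (1), $f_{d+1}(g)$ is a multiple of the average of \eqref{Theta} over $h\gp K_d$. By Poisson summation there is $\zeta\in\F^d$ such that $h^{-1}(x+\zeta)$ lies in $\vq^{-1}\widehat\vo^d$ at the finite places and is bounded at infinity. Take $w={}^t(-\zeta,1,0,\dots,0)$. Then
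$$ g^{-1}w=\kappa'^{-1}t_{d+1}^{-1}\cdot{}^t(-h^{-1}(x+\zeta),1,0,\dots,0). $$
This is bounded at infinity and lies in $\vd^{k-d-1}\vq^{-1}\widehat\vo^k$ at the finite places, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{TestProp}]
\emph{The mass.} The support of $\cW$ shows that $\Psi(g)=0$ unless $e\in S(g)$. For $\gamma\in\GL_i(\F)$ we have
\begin{equation}\label{Freq}
f_i(\gamma n_i(x)g)=\psi(e_i\gamma x)f_i(\gamma g).
\end{equation}
These characters of $x$ are distinct for distinct cosets $\gp P_i(\F)\gamma$. By Parseval's identity and unfolding, the integral of $|f_i|^2$ over $(\gp P_i\gp U_i)(\F)\backslash\Omega$ does not depend on $i$. It equals $\int_{\gp N(\F)\backslash\Omega}|\cW^{\natural}|^2$. On $\Omega$ we have $|\det\tau g|\geq X^{-1}D^{-k\eta}$. Lemmas \ref{LocNA} (3) and \ref{LocA} therefore give
\begin{equation}\label{Norm}
\int_{\gp P(\F)\backslash\Omega}|\Psi|^2\ll\mathbf v\,(XD^{k\eta})^{1+\epsilon}\int_{\gp N(\A)\backslash\gp G(\A)}|\cW|^2|\det|^{1+\epsilon}\ll\mathbf vXD^{O(\eta)}.
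\end{equation}

\emph{The decomposition.} Let $\mathcal R(g)$ be the finite set of $w\in S^{\vee}(g)$ of the form ${}^t(w_1,\dots,w_d,1,0,\dots,0)$. It is unchanged by left multiplication of $g$ by $\gp U_{d+1}(\A)$, and $\mathcal R(\gamma g)=\gamma\mathcal R(g)$ for $\gamma\in\gp P_{d+1}(\F)$. Put $f_{d+1,w}(g)=f_{d+1}(g)/|\mathcal R(g)|$ if $w\in\mathcal R(g)$, and $f_{d+1,w}(g)=0$ otherwise. By Lemma \ref{Support}, $f_{d+1}=\sum_wf_{d+1,w}$. Define
$$ f_{i+1,w}(g)=\sum_{\gamma\in\gp P_i(\F)\backslash\GL_i(\F)}f_{i,\gamma w}(\gamma g),\qquad\Psi_w=f_{k,w}. $$
By induction, $f_{i+1,w}(g)=0$ unless $w\in S^{\vee}(g)$ and $w$ is supported in its first $i$ coordinates. The functions $f_{i,w}$ also satisfy \eqref{Freq}. So the same use of Parseval's identity gives
$$ \int\sum_w|\Psi_w|^2=\int\sum_w|f_{d+1,w}|^2\leq\int|f_{d+1}|^2=\int|\Psi|^2. $$
Since $k-1\geq d+2$, a term $f_{k-1,\gamma w}(\gamma g)$ of $\Psi_w$ vanishes unless $e_{k-1}\gamma w=0$. By \eqref{Freq}, every term is then invariant under $n_{k-1}(tw)=u_{e,w}(t)$ for all $t\in\A$. Thus $\Psi$ is thin.

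\emph{The period.} The function $\varphi$ is bounded and supported on $\Omega$, and $\cW^{\natural}$ is integrable on $\gp N(\F)\backslash\Omega$. So the period unfolds to $\int_{\gp N(\F)\backslash\gp G(\A)}\cW^{\natural}\varphi$. We insert (E1), move the contour to $\Re s_i=2$, and apply Lemma \ref{LocNA} (2). Since $\Delta=D^{k(k-1)/2}/X$, we have
$$ \Delta^{-\Sigma s/b}D^{(k-1)m\Sigma s/2}=X\prod_iQ^{m(s_i-1)/2}. $$
Moving the contour to $\Re s_i=1-\sigma$ gives \eqref{Period}.
\end{proof}

\subsection{Linearization}

For the rest of \S4, and in \S5.2, we assume $D^{2k\eta}\leq N\leq D$. Call $g\in\Omega$ \emph{balanced} if $\theta_Z(\Lambda_g)=\theta_Z(\vb\Lambda_g^*)=0$ for $Z=N^{-1/k}$.

Let $g$ be balanced. By Minkowski's theorem and transference, all successive minima of $\Lambda_g$, $\Lambda_g^*$ and $\vb\Lambda_g^*$ lie between $N^{-O(1)}$ and $N^{O(1)}$. In particular $|S^{\vee}(g)|\leq N^{O(1)}$. The first minimum $\lambda_1$ of $\Lambda_g$ satisfies $\lambda_1^{-kr}\ll N^{1+1/k}D^{O(\eta)}$. Hence, for every $\F$-hyperplane $V'\subset V$,
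\begin{equation}\label{Count}
|S(g)|\ll N^{1+1/k}D^{O(\eta)},\qquad|S(g)\cap V'|\leq H_0,\quad\text{where }H_0\ll N^{1-1/k^2}D^{O(\eta)}.
\end{equation}

Let $\cK\subset V^*\otimes_{\Q}V$ be the kernel of the $\Q$-linear map $w\otimes v\mapsto vw\in\F$. The group $\gp G(\F)$ acts on $\cK$ by $w\otimes v\mapsto\gamma w\otimes v\gamma^{-1}$. Let $\cK_g=\cK\cap(\vb\Lambda_g^*\otimes_{\mathbb Z}\Lambda_g)$, with the tensor product length.

\begin{lemma}\label{Linear}
Fix $B\geq1$. To each balanced $g$ one can attach a $\Q$-subspace $\mathsf L(g)\subset\cK$ with the following properties.
\begin{itemize}
\item[(1)] $\mathsf L(\gamma g)=\gamma\mathsf L(g)$ for $\gamma\in\gp G(\F)$.
\item[(2)] $\mathsf L(g)$ is spanned by vectors of $\cK_g$ of length at most $N^{O_B(1)}$. It contains $w\otimes v$ whenever $v\in S(g)$, $w\in S^{\vee}(g)$ and $vw=0$.
\item[(3)] Let $g\in\Omega$, let $ew=0$, and put $g_t=u_{e,w}(t)g$. The probability that $t\in\F\backslash\A$ makes $g_t$ balanced and $\mathsf L(g_t)$ not invariant under $u_{e,w}(\F)$ is $O(N^{-B})$.
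\end{itemize}
\end{lemma}
\begin{proof}
Let $M=\dim_{\Q}\cK$. Choose $C=O(1)$, $C\geq1$, such that the first minimum of $\cK_g$ is at least $N^{1-C}$ for balanced $g$. Define
$$ R_0=N^{3k+1},\qquad\varrho_i=N^{BM^2}R_i,\qquad R_{i+1}=(N^C\varrho_i)^M. $$
Let $\mathsf L_i(g)$ be the span of the vectors of $\cK_g$ of length at most $R_i$. Take the least $i$ with $\mathsf L_i(g)=\mathsf L_{i+1}(g)$, so that $i\leq M$, and put $\mathsf L(g)=\mathsf L_i(g)$. Properties (1) and (2) are clear.

We prove (3), writing $u=u_{e,w}$. The event is invariant under $\F$ and under an open subgroup of $\A_{\fin}$. So we may take $t$ in the quotient of $\F_{\infty}$ by a lattice. Choose $t_1\in\F_{\infty}$ lying in no proper rational subspace. By Fatou's lemma it suffices to bound the upper density of the event on each line $t=t_0+xt_1$. Along such a line, $\cK_{g_t}$ moves by a one-parameter unipotent group.

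The set of $t\in\F_{\infty}$ for which $u(t)$ preserves a given rational subspace of $\cK\otimes\R$ is a rational subspace of $\F_{\infty}$. Hence a rational subspace is invariant under $u(\R t_1)$ if and only if it is invariant under $u(\F)$. The covolume of such a subspace is constant along the line.

Fix $i\leq M$. Among the invariant rational subspaces, including $0$, let $\mathsf L_*$ minimize $\covol(\mathsf L)/\varrho_i^{\dim\mathsf L}$. Then every invariant rational subspace of dimension $j$ in $\cK/\mathsf L_*$ has covolume at least $\varrho_i^j$. Apply (Q2) to the quotient lattice, rescaled by $\varrho_i^{-1}$. Outside a set of $x$ of upper density $O(N^{-B})$, the quotient has no nonzero vector of length at most $R_i$. For these $x$ we have $\mathsf L_i(g_t)\subset\mathsf L_*$.

On the other hand, $\covol(\mathsf L_*)\leq\varrho_i^{\dim\mathsf L_*}$. If $g_t$ is balanced, Minkowski's second theorem gives $\mathsf L_*\subset\mathsf L_{i+1}(g_t)$. Outside the union of the $M+1$ exceptional sets, $\mathsf L(g_t)$ is therefore one of the invariant spaces $\mathsf L_*$.
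\end{proof}

\subsection{The Main Inequality}

\begin{proof}[Proof of Proposition \ref{MainIneq}]
Apply Lemma \ref{Linear} with $B$ large in terms of $k,r$. For balanced $g$ define
$$ \cX(g)=\{v\in S(g):\text{ for some }w\in S^{\vee}(g),\ vw=0\text{ and }u_{v,w}(\F)\text{ preserves }\mathsf L(g)\}. $$
We split $\gp P(\F)\backslash\Omega$ into three parts, and apply the Cauchy--Schwarz inequality on each.

\emph{(i) $g$ is not balanced.} By Poisson summation,
$$ |S(g)|\ll\covol(\Lambda_g)^{-1}\#\{w\in\Lambda_g^*:\|g_{\infty}^{-1}w\|\leq1\}\ll ND^{O(\eta)}\left(1+\theta_Z(\Lambda_g^*)\right),\qquad Z\asymp D^{k\eta}/N. $$
Proposition \ref{MassProp} bounds the integral of $|\varphi|^2|S(g)|$ over the unbalanced part of $\gp G(\F)\backslash\Omega$ by $O(\cV N^{1-1/k^2}D^{O(\eta)})$. So this part is acceptable.

\emph{(ii) $g$ is balanced and $e\in S(g)\setminus\cX(g)$.} Call this set $\mathcal E$. On it we have $|\Psi|^2\leq N^{O(1)}\sum_w|\Psi_w|^2$. If $g\in\mathcal E$ and $\Psi_w(g)\neq0$, then $\mathsf L(g)$ is not invariant under $u_{e,w}(\F)$. We integrate first over the compact abelian group $\gp U_{k-1}(\F)\backslash\gp U_{k-1}(\A)$. For each $w$, we average inside it over $u_{e,w}(\F\backslash\A)$, along which $\Psi_w$ is constant. Lemma \ref{Linear} (3) gives
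$$ \int_{\mathcal E}|\Psi|^2\ll N^{O(1)-B}\int\sum_w|\Psi_w|^2\ll N^{-1}\cM $$
for our choice of $B$. By \eqref{Count}, $\int_{\mathcal E}|\varphi|^2\ll\cV N^{1+1/k}D^{O(\eta)}$. So this part is acceptable too.

\emph{(iii) $g$ is balanced and $e\in\cX(g)$.} It suffices to show that
\begin{equation}\label{Last}
\int_{g\text{ balanced}}|\varphi(g)|^2\,|\cX(g)|\,dg\ll\cV N^{1-1/k^2}D^{O(\eta)},
\end{equation}
the integral being taken modulo $\gp G(\F)$. The points with $|\cX(g)|\leq k^2H_0$ contribute an acceptable amount.

Suppose $|\cX(g)|>k^2H_0$, and fix a covector $w$ for each $v\in\cX(g)$. Choose $v_1,\dots,v_k\in\cX(g)$ independently at random, with covectors $w_1,\dots,w_k$. There are $k(k-1)$ events $v_iw_l=0$ with $i\neq l$, and $k$ events $v_i\in{\rm span}(v_1,\dots,v_{i-1})$. By \eqref{Count}, each has probability less than $k^{-2}$. So some choice avoids all of them. By Lemmas \ref{Alternating} and \ref{SmallForm} below, $g$ then carries a small form in the sense of \S5.2.

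By Lemma \ref{FewClasses}, the balanced points carrying a small form occupy a proportion $O(N^{O(1)}D^{-1/(2r)+\epsilon})$ of each orbit of $\F^{\times}\backslash\A^{(1)}$. The function $|\varphi|$ is constant on these orbits. So such points contribute $O(\cV N^{O(1)}D^{-1/(2r)+\epsilon})$ to \eqref{Last}. This is acceptable for $N\leq D^{c_0}$, if $c_0$ is small in terms of $k,r$.
\end{proof}

\section{Complements}

\subsection{Groups Generated by Transvections}

\begin{lemma}\label{Alternating}
Let $v_1,\dots,v_k$ be a basis of $V$. Let $w_1,\dots,w_k\in V^*$ satisfy $v_iw_i=0$, and $v_iw_l\neq0$ for $i\neq l$. Let $\mathsf L\subset V^*\otimes_{\Q}V$ be a $\Q$-subspace which contains $w_1\otimes v_1$ and is invariant under every $u_{v_i,w_i}(\F)$. Then there is a nonzero $\F$-linear map $\mathsf B:V\to V^*$ with $\mathsf Bv\otimes v\in\mathsf L$ for all $v\in V$.
\end{lemma}
\begin{proof}
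Let $\gp H$ be the connected $\F$-group generated by the $u_{v_i,w_i}$. Let $\mathcal O\subset V\times V^*$ be the closure of the $\gp H$-orbit of $(v_1,w_1)$. The groups $u_{v_i,w_i}(\F)$ generate a Zariski dense subgroup of ${\rm Res}_{\F/\Q}\gp H$. Hence $w\otimes v\in\mathsf L$ for all $(v,w)\in\mathcal O(\F)$. It suffices to show that $\mathcal O$ contains the graph of a nonzero linear map.

Let $E$ be the span of the $w_i$, and $W\subset V$ its annihilator. A nonzero submodule of $E$ contains some $w_i$, since the $v_i$ form a basis. It then contains every $w_l$. This holds over any extension of $\F$, so $E$ is absolutely irreducible. By (Q3), the image of $\gp H$ in $\GL(E)$ is $\SL(E)$ or a symplectic group.

The kernel of this action is a submodule of the vector group $1+E\otimes_{\F}W$, so it equals $1+E\otimes_{\F}W_0$ for some $W_0\subset W$. Then $\gp H$ acts on $V/W_0$ through a semisimple group, and $W/W_0$ is a trivial direct summand. But no nonzero column is fixed by $\gp H$. Hence $W_0=W$. Since $v_1\notin W$, it follows that $\mathcal O$ is the full preimage of the closure of the corresponding orbit in $(V/W)\times E$.

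In the symplectic case, which includes $\dim E=2$, let $\mathsf B:V/W\to E$ be an equivariant isomorphism. As $u_{v_1,w_1}$ preserves it, we can scale it so that $\mathsf Bv_1=w_1$. Then $\mathcal O$ is the graph of $\mathsf B$. In the remaining case, $\mathcal O=\{(v,w):w\in E,\ vw=0\}$, and we take $\mathsf Bv=(vw_1)w_2-(vw_2)w_1$.
\end{proof}

\subsection{Ideal Classes Carrying a Small Form}

We say that $g$ \emph{carries a small form} if there is a nonzero $\F$-linear map $\mathsf B:V\to V^*$ which sends $\Lambda_g$ into $\vb\Lambda_g^*$ and has operator norm at most $N^{C_1}$ for the lengths on these lattices. The constant $C_1=C_1(k,r)$ is fixed by the next lemma.

\begin{lemma}\label{SmallForm}
Let $g$ be balanced. If $\mathsf L(g)$ satisfies the conclusion of Lemma \ref{Alternating}, then $g$ carries a small form.
\end{lemma}
\begin{proof}
Consider the nonzero $\Q$-space of all $\Q$-linear maps $\mathsf B$ with $\mathsf Bv\otimes v\in\mathsf L(g)$ for every $v$. In reduced bases of $\Lambda_g$ and $\vb\Lambda_g^*$, the space $\mathsf L(g)$ is spanned by integer vectors of size $N^{O(1)}$. So our space is cut out by integer linear equations of size $N^{O(1)}$. By Cramer's rule it contains a nonzero integer matrix $\mathsf B$ of size $N^{O(1)}$.

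Since $\mathsf L(g)\subset\cK$, we have $v(\mathsf Bv)=0$ in $\F$ for all $v$. Hence $v'(\mathsf Bv)=-v(\mathsf Bv')$ for all $v,v'$. The right side is $\F$-linear in $v$, so $\mathsf B$ is $\F$-linear.
\end{proof}

\begin{lemma}\label{FewClasses}
Let $g$ be balanced. For $z\in\F^{\times}\backslash\A^{(1)}$, the probability that $zg$ carries a small form is $O(N^{O(1)}D^{-1/(2r)+\epsilon})$.
\end{lemma}
\begin{proof}
Give $V^*$ the norms $\|g_{\upsilon}^{-1}w\|_{\upsilon}$. If $W\subset V^*$ has dimension $j$, then $W\cap\Lambda_g^*$ has covolume $\asymp D^{-j/2}\Ht(W)$. This covolume is at least $N^{-O(1)}$, because $g$ is balanced. By (Q4), every subspace of dimension $j$ of ${\rm Hom}_{\F}(V,V^*)=V^*\otimes_{\F}V^*$ has height at least $D^jN^{-O(1)}$.

Let $\mathsf a$ be an idele whose finite part generates $\vb\vd^{-1}$ and whose archimedean components equal $N^{C_1+1}$. Then $|\mathsf a|\leq DN^{O(1)}$. A small form $\mathsf B$ for $zg$ satisfies $\|\mathsf B\|_{\upsilon}\leq|z^2\mathsf a|_{\upsilon}$ at every place.

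Among the small forms for all the $zg$, choose a maximal linearly independent family $\mathsf B_1,\dots,\mathsf B_j$, belonging to $z_1,\dots,z_j\in\A^{(1)}$. Let $\mathsf B$ be a small form for some $zg$. Write $\mathsf B=\sum_lx_l\mathsf B_l$ with $x_l\in\F$, and choose $i$ with $x_i\neq0$. Replacing $\mathsf B_i$ by $\mathsf B$ in the wedge product, we obtain
$$ |x_iz^{-2}|_{\upsilon}\leq\frac{|\mathsf a|_{\upsilon}^j\prod_{l\neq i}|z_l|_{\upsilon}^2}{\|\mathsf B_1\wedge\dots\wedge\mathsf B_j\|_{\upsilon}}=:Y_{i,\upsilon},\qquad\prod_{\upsilon}Y_{i,\upsilon}\leq N^{O(1)}. $$
The numbers $Y_{i,\upsilon}$ do not depend on $z$. There are $N^{O(1)}$ integral ideals of norm $N^{O(1)}$. So the set of $x\in\A^{(1)}$ with $|x|_{\upsilon}\leq Y_{i,\upsilon}$ for all $\upsilon$ has volume $O(N^{O(1)})$. By (Q5), $z^2$ is confined to a subset of probability $O(N^{O(1)}D^{-1/2+\epsilon})$ of the Arakelov class group.

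This group is an extension of ${\rm Cl}(\F)$ by a torus. So squaring pushes its Haar measure to that of a subgroup of index $|{\rm Cl}(\F)[2]|$. The second bound in (Q5) finishes the proof.
\end{proof}

\subsection{Amplification}

\begin{proof}[Proof of Theorem \ref{SecondThm}]
Here $\pi'$ is trivial, so $m=1$ and $b=k$. Take $c<\beta-n$ so small that $XD^{-k^2/2}$ lies between $D^{-c_0/4}$ and $D^{c_0/4}$. Put
$$ L=D^{c_0/(2k)},\qquad N=L^kXD^{-k^2/2}\in[D^{c_0/4},D^{3c_0/4}], $$
so that $L^k\leq N^2$. Let $\cP$ be the set of prime ideals with norm in $[L,2L]$. The zero-free half-plane and the explicit formula give $|\cP|\asymp L/\log L$ for large $D$.

Let $\Psi$ and $\Psi_w$ be as in \S4.2, except that we define $\mathcal R(g)$ using only the covectors of length $O(1)$ provided by Lemma \ref{Support}. Put
$$ T_{\vp}f(g)=\Nr(\vp)^{-(k-1)/2}\int_{\gp K_{\vp}\diag(\varpi,1,\dots,1)\gp K_{\vp}}f(gx^{-1})\,dx,\qquad\Psi'=\Big(\sum_{\vp\in\cP}T_{\vp}\Big)^k\Psi. $$

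By Shintani's formula and Pieri's rule, $T_{\vp}$ acts on the coefficients of $\cW_{\vp}$ by adding one box to $\lambda$ in all possible ways. Each new coefficient, indexed by a family of partitions of total norm $x$, is thus a sum of $O(x^{\epsilon})$ old ones. Each old coefficient occurs $O(|\cP|^k)$ times. The proof of \eqref{Norm} then gives
$$ \int_{\gp P(\F)\backslash\Omega}|\Psi'|^2\ll\mathbf vX|\cP|^kD^{O(\eta)}. $$

Let $p_i\leq2L$ be the rational prime below $\vp_i$. We assign the piece $T_{\vp_1}\cdots T_{\vp_k}\Psi_w$ to the covector $p_1\cdots p_kw$. On the support of this piece, that covector lies in $\vb\Lambda_g^*$ and has length $O(L^k)$. Right convolution preserves the left invariance under $u_{e,w}(\A)$. By the triangle inequality, the total squared norm of the pieces grows by a factor $O(L^{k(k+1)})$, which is at most $N^{3k}$. So $\Psi'$ is thin of mass $O(\mathbf vX|\cP|^kD^{O(\eta)})$, and Proposition \ref{MainIneq} gives
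$$ \int\Psi'\varphi\ll\mathbf vX|\cP|^kN^{-1/(2k^2)}D^{O(\eta)}. $$

Put $A(s)=|\cP|^{-1}\sum_{\vp\in\cP}(L/\Nr(\vp))^s$. Formula \eqref{Period} holds for $\Psi'$, with its integrand multiplied by
$$ |\cP|^kL^{\Sigma s}\Big(\sum_iL^{-s_i}A(s_i)\Big)^k=|\cP|^k\sum_{j_1+\dots+j_k=k}\frac{k!}{j_1!\cdots j_k!}\prod_iL^{(1-j_i)s_i}A(s_i)^{j_i}. $$
If some $j_i\geq2$, we move $s_i$ to the line $\Re s_i=1$. Such a term contributes $O(\mathbf vX|\cP|^kL^{-\sigma}D^{O(\eta)})$.

Only the term $j_1=\dots=j_k=1$ remains. Hence \eqref{Smoothed} holds with $A\cL$ in place of $\cL$, up to an additional error $O(L^{-\sigma}D^{O(\eta)})$. The function $A$ is bounded in the critical strip, and $|A(1-\sigma+it)|\gg1$ for $|t|\leq1$. The proof now ends as in \S\ref{Reduction}.
\end{proof}

\end{document}
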